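\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,amscd,enumerate}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\MTSO}{\mathrm{MTSO}}
\newcommand{\MTtheta}{\mathrm{MT}\theta}
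\newcommand{\hq}{/\!\!/}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The stable moduli space of all oriented four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the group completion, under connected sum, of the moduli space of all closed oriented smooth $4$-manifolds, with no restriction on the fundamental group. It is the product of $\Omega^\infty \MTSO(4)$, $QS^0$, and the free infinite loop space on a space of primes: freely indecomposable groups equipped with a $4$-dimensional homology class.

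There are similar results for spin manifolds, and in higher even dimensions for manifolds with highly connected universal cover.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

For a closed connected oriented smooth manifold $M$ of dimension $d$, let $\Diff(M,D^d)$ be the topological group of those diffeomorphisms which fix an embedded disc pointwise. Connected sum makes
$$\cM_d = \coprod_{[M]} B\Diff(M,D^d)$$
an algebra over the little $d$-discs operad. The theorem of Madsen and Weiss \cite{MW} identifies the group completion $\Omega B\cM_2$ with $\Omega^\infty\MTSO(2)$. The purpose of this paper is to identify $\Omega B\cM_4$.

In any dimension $d=2n$, Galatius and Randal-Williams \cite{GRW} have described the homological effect of inverting the single manifold $S^n\times S^n$. Their description depends on the tangential $(n-1)$-type of the manifold being stabilised, so in dimension $4$ it depends on the fundamental group, and it involves both the automorphisms of that group and the $\MTSO(4)$-homology of its classifying space. Connected sum with other manifolds changes the fundamental group. Our main result says, roughly, that when these are inverted too, the fundamental group separates into its prime factors, and each prime factor remembers nothing about the manifold except a fundamental class.

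\subsection{Statement of the main theorem}

Call a group \emph{prime} if it is neither trivial, nor infinite cyclic, nor a free product of two non-trivial groups. For a space $K$ write
$$Z(K) = \Omega^{\infty+4}(H\bZ\wedge K_+)$$
for its space of $4$-cycles, so that $\pi_iZ(K) = H_{4+i}(K;\bZ)$. The monoid $\hAut(K)$ of unbased homotopy automorphisms acts on it.

\begin{definition}\label{defn:primes}
The \emph{space of primes} is the disjoint union of homotopy orbit spaces
$$\cP = \coprod_{[\pi]} Z(B\pi)\hq\hAut(B\pi),$$
taken over the isomorphism classes of finitely presented prime groups. We write $\Sym(\cP)=\coprod_{m\geq 0}\cP^m\hq\Sigma_m$ for the free $E_\infty$-space on $\cP$.
\end{definition}

Thus $\pi_0\cP$ is the set of isomorphism classes of pairs $(\pi,c)$ with $c\in H_4(\pi;\bZ)$. As usual we write $Q=\Omega^\infty\Sigma^\infty$.

\begin{theorem}\label{thm:main}
There is an equivalence of $4$-fold loop spaces
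$$\Omega B\cM_4 \overset{\simeq}\lra \Omega^\infty\MTSO(4)\times QS^0\times Q(\cP_+).$$
\end{theorem}

The first coordinate is the Pontryagin--Thom map. For the other two, recall that by Grushko's theorem $\pi_1(M)\cong G_1*\cdots*G_m*F_k$, with the $G_i$ prime and $F_k$ free. The image of $[M]$ in $H_4(\pi_1(M))=\bigoplus_i H_4(G_i)$ has components $c_i$, and the third coordinate records the unordered collection of pairs $(G_i,c_i)$. The second records the wedge of circles obtained from $B\pi_1(M)$ by coning off the disjoint union of the $BG_i$.

On $\pi_0$, the theorem says that the Grothendieck group of oriented $4$-manifolds under connected sum is free abelian, on $\CP^2$, $\overline{\CP}{}^2$, $S^1\times S^3$, and one manifold for each element of $\pi_0\cP$. That much follows from Kreck's stable classification \cite{Kreck} (see \cite{KPT}), and is closely related to the stable prime decomposition theorem of Kreck, L\"uck and Teichner \cite{KLT}. Theorem \ref{thm:main} may be regarded as the version of their theorem for families.

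\subsection{Stable homology}

The proof shows that most of the simplification takes place upon inverting just one manifold with non-trivial fundamental group, namely $S^1\times S^3$. Write
$$M_g = M\,\sharp\, g\big((S^2\times S^2)\,\sharp\,(S^1\times S^3)\big),$$
and let $\cP(M)\subset\Sym(\cP)$ be the path component of $\{(G_1,c_1),\ldots,(G_m,c_m)\}$.

\begin{theorem}\label{thm:fixed}
Let $M$ be a closed connected oriented smooth $4$-manifold whose universal cover is not spin. Then there is a map
$$\hocolim_{g\to\infty}B\Diff(M_g,D^4)\lra \Omega_0^\infty\MTSO(4)\times Q_0S^0\times\cP(M)$$
inducing an isomorphism on integral homology.
\end{theorem}

The hypothesis can always be arranged by adding one copy of $\CP^2$. For aspherical manifolds we obtain a stable form of rigidity.

\begin{corollary}\label{cor:aspherical}
Let $N$ be a closed oriented aspherical $4$-manifold and $M=N\sharp\CP^2$. Then $\hocolim_g B\Diff(M_g,D^4)$ has the integral homology of
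$$\Omega_0^\infty\MTSO(4)\times Q_0S^0\times B\hAut^+(N).$$
If $N$ is hyperbolic then the last factor is the classifying space of the finite group $\mathrm{Isom}^+(N)$, and the rational cohomology is the polynomial ring on the Miller--Morita--Mumford classes $\kappa_{e^ap_1^b}$ with $a+b\geq 2$.
\end{corollary}

For comparison, if one stabilises only by $S^2\times S^2$ then by \cite{GRW} one finds the homology of a component of $\Omega^\infty(\MTSO(4)\wedge B\pi_+)\hq\Aut(\pi)$, where $\pi=\pi_1(M)$. The effect of $S^1\times S^3$ is twofold. Based automorphisms of $B\pi$ are replaced by unbased automorphisms of the prime factors, and the contribution of $(\tau_{\geq 0}\MTSO(4))\wedge B\pi$ disappears entirely.

\subsection{Other tangential structures and higher dimensions}\label{sec:intro-theta}

We shall work throughout in the following generality. Let $n\geq 2$, and let $\theta:B\to BO(2n)$ be the pullback of a fibration $B'\to BO$ such that
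\begin{enumerate}[(i)]
\item $B'$ is $(n-1)$-connected and $\pi_n(B')$ is finitely generated, and
\item $\pi_{-1}\MTtheta=0$, where $\MTtheta$ is the Thom spectrum of $-\theta^*\gamma_{2n}$.
\end{enumerate}
For $i<0$ the group $\pi_i\MTtheta$ is the bordism group of $(2n+i)$-manifolds with stable tangential $B'$-structure. So we may take $B'=BSO$ for $2n=4$, and $B'=B\mathrm{Spin}$ for $2n=4$, $6$ or $8$.

Fix a constant $\theta$-structure on $\bR^{2n}$, and let
$$\cM^\theta=\coprod_{[W]}\Bun^\theta_\partial(TW)\hq\Diff_\partial(W).$$
Here $W$ runs through the compact connected manifolds with boundary $S^{2n-1}$ whose universal cover is $(n-1)$-connected, and $\Bun_\partial^\theta(TW)$ is the space of bundle maps $TW\to\theta^*\gamma_{2n}$ which agree along the boundary with the structure on $D^{2n}\subset \bR^{2n}$. When $2n=4$ the condition on the universal cover is vacuous, and if also $B'=BSO$ then $\cM^\theta\simeq\cM_4$. Let $\cM_0^\theta\subset\cM^\theta$ consist of those $W$ for which $\pi_n(W)\to\pi_n(B)$ is onto.

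Define $\cP^\theta$ as in Definition \ref{defn:primes}, but using the prime groups of type $\mathrm{F}_n$ (those having a classifying space with finite $n$-skeleton) and the spaces
\begin{equation}\label{eq:Z}
Z(K)=\Omega^\infty\big((\tau_{\leq -2}\MTtheta)\wedge K_+\big).
\end{equation}
This extends the earlier definition, since $\tau_{\leq-2}\MTSO(4)\simeq\Sigma^{-4}H\bZ$. Finally, let $h,u\in\pi_0\cM^\theta$ be the classes of the punctured manifolds $S^n\times S^n$ and $S^1\times S^{2n-1}$, with $\theta$-structures to be specified in Section \ref{sec:gc}.

\begin{theorem}\label{thm:theta}
There is a map of $E_{2n}$-algebras
$$\cM^\theta\lra\Omega^\infty\MTtheta\times QS^0\times\Sym(\cP^\theta)$$
which induces
\begin{enumerate}[(i)]
\item an isomorphism from $H_*(\cM^\theta_0;\bZ)[h^{-1},u^{-1}]$ to the homology of the target;
\item an equivalence $\Omega B\cM^\theta\simeq\Omega^\infty\MTtheta\times QS^0\times Q(\cP^\theta_+)$.
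\end{enumerate}
\end{theorem}

The theorem of \cite{GRW} reduces this to a problem about automorphisms of free products, with coefficients in infinite loop spaces. We solve that problem by resolving the classifying space of each prime factor by finite sets. This relies on the contractibility of the outer space of a free product \cite{GL1,GL2}, on stability for graphs with marked points \cite{HV,HVW}, and on the contractibility of spaces of finite subsets \cite{CN,BD}. The factor $QS^0$ is then identified by Galatius' theorem \cite{Gal}.

Several steps have precedents. For a union of circles, Theorem \ref{thm:stability} below is a stable form of a theorem of Hatcher and Wahl \cite{HW}; other stability theorems for free products are proved in \cite{HW2,CDG}. A colimit over graphs like that of Proposition \ref{prop:spine} is used for moduli spaces of $3$-manifolds in \cite{BBS}. The idea of deducing twisted vanishing theorems from stability for marked points is taken from \cite{HW,RW}; for free groups see also \cite{DV}.

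\begin{remark}
These results build on \cite{GRW} and do not supersede it. We obtain no stable range, and indeed in dimension $4$ homological stability with respect to $S^2\times S^2$ fails \cite{KL}. We do not treat non-orientable or odd-dimensional manifolds, and for $2n\geq 6$ we do not determine $\Omega B\cM_{2n}$ itself.
\end{remark}

\section{Definitions}\label{sec:defs}

We work in the $\infty$-categories $\cS$ and $\cS_*$ of spaces and pointed spaces, so all colimits and fibres are meant in the homotopical sense. The \emph{space} of objects of a given kind means the $\infty$-groupoid of such objects, that is, the disjoint union of the classifying spaces of their homotopy automorphisms. Homology has integer coefficients. A \emph{$1$-type} is a space all of whose components are aspherical. We call it \emph{small} if it has finitely many components, each with finitely generated fundamental group.

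\subsection{Graph extensions}

\begin{definition}
Let $K$ be a small $1$-type. A \emph{graph extension} of $K$ is a map $K\to X$ which is surjective on $\pi_0$ and is equivalent, under $K$, to a relative CW complex having finitely many cells, all of dimension at most $1$. Let $\cU(K)$ be the space of graph extensions of $K$. Pushout makes $\cU$ a functor.

Let $\cX(K)\subset\cU(K_+)$ be the subspace on which $X$ is connected.
\end{definition}

The target of a graph extension is again a $1$-type, and $K\to X$ is injective on all fundamental groups. We write
$$\cF=\cU(*)=\cX(\emptyset)\simeq\coprod_{k\geq 0}B\Aut(F_k)$$
for the space of finite wedges of circles. The map $K_+\to *$ induces $q:\cU(K_+)\to\cF$, which sends $X$ to the cofibre of $K_+\to X$.

The operation $\sigma(X)=X\vee S^1$ is an endomorphism of $\cU(K_+)$, natural in $K$ and commuting with $q$. A map commuting with $\sigma$ will be called a \emph{stable homology equivalence} if it induces an isomorphism on the homology $H_*(-)[\sigma^{-1}]$ of the mapping telescopes. Such maps have the $2$-out-of-$3$ property and are closed under colimits. In particular, a map over a base on which $\sigma$ acts trivially is a stable homology equivalence if it is one on each fibre. The map $\sigma:\cF\to\cF$ is itself an example.

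\begin{theorem}\label{thm:stability}
For every small $1$-type $K$, the map $q:\cX(K)\to\cF$ is a stable homology equivalence.
\end{theorem}

We prove this in Sections \ref{sec:resolution} and \ref{sec:induction}.

\subsection{Prime decomposition}

Let $\cG$ be the space of pointed connected $1$-types whose fundamental group has type $\mathrm{F}_n$. Let $\cG'$ be the space of pairs $(K,X)$, where $K$ is a finite disjoint union of classifying spaces of prime groups of type $\mathrm{F}_n$, and $X\in\cX(K)$. Both are $E_\infty$-spaces, by wedge sum in $X$ and disjoint union in $K$.

\begin{lemma}\label{lem:grushko}
The forgetful map $\cG'\to\cG$ is an equivalence.
\end{lemma}

\begin{proof}
Let $X\in\cG$ have fundamental group $G$, and identify spaces over $X$ with spaces with a $G$-action. Then the fibre over $X$ is the groupoid of those $G$-sets which are isomorphic to $\coprod_iG/G_i$ for some decomposition $G=G_1*\cdots*G_m*F_k$ with the $G_i$ prime. (The $G_i$ automatically have type $\mathrm{F}_n$, being retracts of $G$.) This groupoid is non-empty by Grushko's theorem. It is connected because, by Kurosh's theorem, the conjugacy classes of the $G_i$ do not depend on the decomposition. Its objects have no non-trivial automorphisms because the $G_i$ are self-normalising and pairwise non-conjugate.
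\end{proof}

From now on write $E=\MTtheta$, $E'=\tau_{\geq 0}E$ and $\Lambda=\tau_{\leq-2}E$. As $\pi_{-1}E=0$ there is a cofibre sequence
\begin{equation}\label{eq:trunc}
E'\lra E\lra\Lambda.
\end{equation}

\begin{construction}\label{const:Psi}
Let
$$\cA=\colim_{X\in\cG}\Omega^\infty(E\wedge X)$$
be the space of pairs $(X,a)$ with $a\in\Omega^\infty(E\wedge X)$. It is an $E_\infty$-space, with sum $(X\vee X',a+a')$, and we let $\sigma$ act by adding $(S^1,0)$.

Given $(X,a)$, let $K_+\to X$ be the graph extension supplied by Lemma \ref{lem:grushko}. Its cofibre $q(X)$ is a wedge of circles, so $\Lambda\wedge q(X)$ has homotopy only in negative degrees, and therefore
$$Z(K)=\Omega^\infty(\Lambda\wedge K_+)\lra\Omega^\infty(\Lambda\wedge X)$$
is an equivalence. Let $c\in Z(K)$ correspond to the image of $a$. Since $Z$ takes finite disjoint unions to products, the space of all such pairs $(K,c)$ is $\Sym(\cP^\theta)$. We have defined a map of $E_\infty$-spaces
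$$\Psi:\cA\lra\cF\times\Sym(\cP^\theta),\qquad (X,a)\longmapsto\big(q(X),(K,c)\big).$$
It commutes with $\sigma$, which acts trivially on $\Sym(\cP^\theta)$.
\end{construction}

\begin{theorem}\label{thm:Psi}
The map $\Psi$ is a stable homology equivalence.
\end{theorem}

This will be deduced from Theorem \ref{thm:stability} in Section \ref{sec:coefficients}. Manifolds return only in Section \ref{sec:gc}.

\section{Proof of Theorem \ref{thm:stability}: resolution by finite sets}\label{sec:resolution}

In this section we show that the functor $\cU$ is determined by its values on finite sets, and prove a lemma about functors with this property.

\subsection{A colimit over graphs}

Let $\cC$ be the category whose objects are the finite connected pointed graphs $\Gamma$ in which each vertex other than the basepoint has valence at least $3$, and whose morphisms are forest collapses followed by pointed isomorphisms. Write $L(\Gamma)$ for the set of half-edges at the basepoint. Let $\Gamma^\circ$ be obtained from $\Gamma$ by splitting the basepoint into one univalent vertex for each of these half-edges, so that $L(\Gamma)\subset\Gamma^\circ$.

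Suppose that $\phi:\Gamma\to\Gamma'$ collapses the forest $F$. An element of $L(\Gamma')$ is a half-edge of $\Gamma$, and its endpoint in $\Gamma^\circ$ is joined by a possibly constant path in $F$ to exactly one point of $L(\Gamma)$. This defines $\phi^*:L(\Gamma')\to L(\Gamma)$. Collapsing $F$ in $\Gamma^\circ$ gives a homotopy equivalence
$$\Gamma^\circ\lra L(\Gamma)\cup_{L(\Gamma')}(\Gamma')^\circ$$
under $L(\Gamma)$, and these maps are compatible with composition. Hence sending $f:L(\Gamma)\to K$ to $K\cup_f\Gamma^\circ$ defines a map
\begin{equation}\label{eq:spine}
\colim_{\Gamma\in\cC}K^{L(\Gamma)}\lra\cU(K),
\end{equation}
natural in the small $1$-type $K$.

We need the following theorem of Guirardel and Levitt \cite{GL1} (see also \cite[Section 6]{GL2}). Let $G=G_1*\cdots*G_m*F_k$ be finitely generated, with the $G_i$ prime and infinite. Consider the minimal simplicial $G$-trees without inversions or vertices of valence $2$, whose edge stabilisers are trivial and whose non-trivial vertex stabilisers are the conjugates of the $G_i$. Then the poset of isomorphism classes of such trees, ordered by equivariant collapse, is contractible. (Its realisation is the spine of the outer space of $G$. If $G=G_1$ the only such tree is a point.)

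\begin{proposition}\label{prop:spine}
The map \eqref{eq:spine} is an equivalence.
\end{proposition}

\begin{proof}
The map is natural and $K$ is a retract of $K\times S^1\times S^1$, so we may assume that each component of $K$ has infinite prime fundamental group.

The source of \eqref{eq:spine} is the classifying space of the category of pairs $(\Gamma,f)$. Its fibre over $X\in\cU(K)$ is thus the classifying space of the category of such pairs equipped with an equivalence $K\cup_f\Gamma^\circ\simeq X$ under $K$. This category is the product of the corresponding categories for the components of $X$, so we may assume that $X$ is connected. Let $G=\pi_1(X)$, and let the $G$-set $V$ be the fibre of $K\to X$. As in Lemma \ref{lem:grushko}, $V\cong\coprod_iG/G_i$ where the $G_i$ are the prime factors of $G$.

Let $\cT$ be the following category. An object is a $G$-tree $T$ with finitely many orbits of cells, containing $V$ as an invariant set of vertices, such that $G$ acts freely on $T\setminus V$ and every vertex outside $V$ has valence at least $3$. A morphism is an equivariant forest collapse which is the identity on $V$. Pulling back to the universal cover of $X$ turns $K$ into $V$ and $K\cup_f\Gamma^\circ$ into such a tree, and this is an equivalence from the category above to $\cT$. Its inverse sends $T$ to $\Gamma=(T/V)/G$, with $f$ obtained by taking homotopy orbits of the map to $V$ from the free $G$-set of half-edges incident to $V$.

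Unless $T$ is a point, the vertices in $V$ have infinite valence, so $T$ has no vertices of valence $1$ or $2$. It is minimal, as otherwise a vertex furthest from a proper invariant subtree would have valence $1$. So $T$ is the convex hull of $V$, and each vertex is the median of three points of $V$. Collapses preserve medians, so there is at most one morphism between any two objects of $\cT$. Conversely, a tree of the kind considered by Guirardel and Levitt contains $V$ in a unique way, as its set of vertices with non-trivial stabiliser. Hence $\cT$ is equivalent to their poset, and is contractible.
\end{proof}

\subsection{Functors on finite sets}

Let $\Fin\subset\cS$ be the category of finite sets. For a functor $N:\Fin\to\cS$, write
$$N[C]=\colim_{(S\to C)\in\Fin_{/C}}N(S)$$
for the value on a space $C$ of its left Kan extension. This construction preserves colimits in $N$, and takes the corepresentable functor $S\mapsto S^T$ to $C^T$. Every $N$ is a colimit of corepresentable functors. It follows that $N[C]$ preserves finite products in $N$, and sifted colimits in $C$.

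\begin{corollary}\label{cor:kan}
For small $1$-types $C$ and $J$, the natural map
$$\cU(-\sqcup J_+)[C]\lra\cU(C\sqcup J_+)$$
is an equivalence.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:spine} it suffices to prove the same statement for the functors
$$C\longmapsto(C\sqcup J_+)^L=\coprod_{T\subset L}C^T\times(J_+)^{L\setminus T},$$
and these are colimits of functors of the form $C\mapsto C^T$.
\end{proof}

Let $R(S)$ be the set of non-empty finite subsets of $S$, made functorial by taking images. The first part of the next lemma, and its proof, are well known \cite{CN}, \cite[3.4.1]{BD}.

\begin{lemma}\label{lem:ran}
Let $C$ be a connected space.
\begin{enumerate}[(i)]
\item The space $R[C]$ is contractible.
\item Let $P:N\to R$ be a natural transformation of functors $\Fin\to\cS$, and let $N'\subset N\times R$ be the subfunctor of those $(y,S_0)$ for which $P(y)\cap S_0\neq\emptyset$. Then $N'[C]\to(N\times R)[C]$ is an equivalence.
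\end{enumerate}
\end{lemma}

\begin{proof}
If $C_\bullet$ is a simplicial set modelling $C$, then $R[C]\simeq|R(C_\bullet)|$. This is connected, being the union of the images of the $C^k$ with $k\geq 1$, all of which contain the singletons. Choose a vertex $x$ as basepoint, and let $e$ be the endomorphism of $\pi_i(|R(C_\bullet)|,x)$ induced by $-\cup x$. Then $e\circ e=e$, and the union map induces $(a,b)\mapsto e(a)e(b)$. Union is idempotent, so $a=e(a)e(a)$. Applying $e$ shows that $e(a)=1$, and hence $a=1$. This proves (i).

By (i) the projection $(N\times R)[C]\to N[C]$ is an equivalence, so for (ii) we must show that $N'[C]\to N[C]$ is one. The construction $N\mapsto N'$ is a base change, and so preserves colimits of functors over $R$. We may therefore assume that $N(S)=S^T$, in which case $P(f)=f(T_0)$ for some non-empty $T_0\subset T$. For non-empty $U\subset T_0$ put
$$N^U(S)=\{(f,S_0)\in S^T\times R(S)\mid f(U)\subset S_0\}.$$
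Then $N'$ is the union of the $N^{\{t\}}$ for $t\in T_0$, and the $N^U$ are their intersections, so $N'$ is the colimit of the $N^U$ over a contractible poset. The map $(f,S_0)\mapsto(f,S_0\cup f(U))$ makes $N^U$ a retract of $N\times R$ over $N$. Thus each $N^U[C]\to N[C]$ is an equivalence, and (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{thm:stability}: the induction}\label{sec:induction}

We argue by induction on the number of non-contractible components of $K$. Informally, the induction step goes as follows. Resolving one component $C$ by finite sets cuts a graph extension open along $C$. The piece containing the basepoint is covered by the inductive hypothesis. The other pieces can be absorbed into it by moving their attaching points around $C$, and Lemma \ref{lem:ran} will show that they contribute nothing.

\subsection{Finite sets}

Suppose that $K$ is a set with $s-1$ elements. Then $\cX(K)\simeq\coprod_kB\Gamma_{k,s}$, where $\Gamma_{k,s}$ is the group of homotopy automorphisms of a connected graph of rank $k$ relative to $s$ marked points. Hatcher, Vogtmann and Wahl \cite{HV,HVW} prove that for $s\geq 1$ the homomorphisms $\Gamma_{k,s}\to\Gamma_{k+1,s}$ and $\Gamma_{k,s}\to\Gamma_{k,s+1}$, which add a loop or a marked point at the basepoint, are isomorphisms on $H_i$ for $k\geq 2i+2$. The first is the composite of the second with the homomorphism $\Gamma_{k,s+1}\to\Gamma_{k+1,s}$ which glues the last marked point to the basepoint, so the latter is an isomorphism in the same range. The map $q$ is a composite of such gluing maps, and is therefore a stable homology equivalence.

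\subsection{Separating the basepoint component}

Now let $K=C\sqcup J$ with $C$ connected and not contractible. By induction, the theorem holds for the union of a finite set with any collection of components of $J$.

For a finite set $S$, let $\cV(S)\subset\cU(S\sqcup J_+)$ be the preimage of $\cX(*\sqcup J)$ under the map induced by $S\to *$. Explicitly, $Y\in\cV(S)$ if and only if each component of $Y$ meets $S$. As $C$ is connected, the preimage of $\cX(*\sqcup J)$ in $\cU(C\sqcup J_+)$ is $\cX(K)$. Restricting the equivalence of Corollary \ref{cor:kan} to these components gives
\begin{equation}\label{eq:V}
\cV[C]\simeq\cX(K).
\end{equation}

For a pointed space $Y$, let $\rho(Y)$ be the result of collapsing the basepoint component to a point. The functor $\rho$ is left adjoint to the inclusion of the pointed spaces with contractible basepoint component.

\begin{definition}
Let $\cQ(S)$ be the space of triples $(S_1,J_1,Y_1)$, where $S_1$ is a proper subset of $S$, $J_1$ is a union of components of $J$, and $Y_1$ is a graph extension of $S_1\sqcup J_1$ each of whose components meets $S_1$. Write $S_0=S\setminus S_1$ and $J_0=J\setminus J_1$.

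We identify such a triple with the space $(Y_1)_+$ under $S\sqcup J_+$, where $S_0$ and $J_0$ are sent to the basepoint. Then $\cQ$ is a functor on $\Fin$: a map $S\to S'$ acts by pushout followed by $\rho$.
\end{definition}

There is a natural transformation $(q,\rho):\cV\to\cF\times\cQ$. It commutes with $\sigma$, which acts trivially on $\cQ$.

\begin{lemma}\label{lem:separate}
The map $(q,\rho):\cV(S)\to\cF\times\cQ(S)$ is a stable homology equivalence for each finite set $S$.
\end{lemma}

\begin{proof}
The fibre of $\rho:\cV(S)\to\cQ(S)$ over $(S_1,J_1,Y_1)$ is $\cX(S_0\sqcup J_0)$, with $Y_0$ corresponding to $Y_0\sqcup Y_1$. On this fibre the map to $\cF$ is $Y_0\mapsto q(Y_0)\vee q((Y_1)_+)$, which is $q$ followed by an iterate of $\sigma$. This is a stable homology equivalence by the inductive hypothesis.
\end{proof}

\subsection{Absorbing the other components}

\begin{proposition}\label{prop:Q}
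The space $\cQ[C]$ is contractible.
\end{proposition}

\begin{proof}
Define the \emph{weight} of a graph extension $A\to Y$ to be the rank of $H_1(Y,A)$, which is the number of $1$-cells minus the number of $0$-cells. Weight is additive over the components of $Y$, is unchanged by pushout, and is zero precisely when $A\to Y$ is an equivalence. Let $\cQ_w(S)\subset\cQ(S)$ be the subspace on which $Y_1$ has weight at most $w$. Applying $\rho$ only discards components, so $\cQ_w$ is a subfunctor, and $\cQ=\colim_w\cQ_w$.

If $Y_1$ has weight zero then, as all its components meet $S_1$, we have $J_1=\emptyset$ and $Y_1\simeq S_1$. Such a triple is determined by $S_0$, so $\cQ_0\simeq R$, and $\cQ_0[C]$ is contractible by Lemma \ref{lem:ran} (i).

Let $w>0$. Let $N(S)$ be the space of pairs $(J_1,Y)$, where $J_1$ is a union of components of $J$ and $Y$ is a graph extension of $S\sqcup J_1$ of weight exactly $w$, each of whose components meets $S$. This is a functor of $S$ by pushout. Let $P(Y)\subset S$ be the non-empty set of those points which lie in a component of positive weight. Each remaining point of $S$ forms a contractible component by itself. For $f:S\to S'$ it follows that $P(f_*Y)=f(P(Y))$: a point of $f(P(Y))$ lies in a component of positive weight by additivity, and any other point of $S'$ again forms a contractible component by itself. So $P:N\to R$ is a natural transformation.

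Define $N\times R\to\cQ_w$ by sending $((J_1,Y),S_0)$ to $\rho(Y\cup_{S_0}*)$, with $J\setminus J_1$ mapping to the basepoint. This discards the components of $Y$ which meet $S_0$, so the result has weight less than $w$ exactly when $S_0$ meets $P(Y)$. In the notation of Lemma \ref{lem:ran} we obtain a commutative square
$$\begin{CD}
N' @>>> N\times R\\
@VVV @VVV\\
\cQ_{w-1} @>>> \cQ_w.
\end{CD}$$
For each $S$ the horizontal maps are inclusions of path components, and the right-hand map is an equivalence between their complements, with inverse
$$(S_1,J_1,Y_1)\longmapsto\big((J_1,Y_1\sqcup S_0),S_0\big).$$
Hence the square is a pushout. By Lemma \ref{lem:ran} (ii) the map $\cQ_{w-1}[C]\to\cQ_w[C]$ is then an equivalence, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Taking the colimit over $\Fin_{/C}$ in Lemma \ref{lem:separate}, and using \eqref{eq:V}, gives a stable homology equivalence $\cX(K)\to\cF\times\cQ[C]$ with first coordinate $q$. By Proposition \ref{prop:Q} this completes the induction.
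\end{proof}

\section{Proof of Theorem \ref{thm:Psi}: stability with coefficients}\label{sec:coefficients}

Fix $(K,c)\in\Sym(\cP^\theta)$. For a functor $G$ from spaces under $K_+$ to pointed spaces, the inclusions $X\to X\vee S^1$ give an endomorphism $\sigma$ of the pointed colimit of $G$ over $\cX(K)$. Put
$$\mathcal{H}_*(G)=\widetilde H_*\Big(\colim_{X\in\cX(K)}G(X)\Big)[\sigma^{-1}].$$
This is the reduced homology of a telescope which preserves colimits in $G$. So it takes cofibre sequences to long exact sequences, and $\mathcal{H}_*$-isomorphisms are closed under colimits. If $G(X)$ is $(r-1)$-connected for all $X\in\cX(K)$, then $\mathcal{H}_i(G)=0$ for $i<r$.

\begin{lemma}\label{lem:coefficients}
Let $F:\cS_*\to\cS$ preserve sifted colimits. Then the natural map $F(X)\to F(*)$ induces an isomorphism $\mathcal{H}_*(F_+)\to\mathcal{H}_*(F(*)_+)$. In particular, if $F$ takes values in pointed spaces and $F(*)\simeq *$, then $\mathcal{H}_*(F)=0$.
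\end{lemma}

\begin{proof}
The $\infty$-category $\cS_*$ is freely generated under sifted colimits by the finite pointed sets, so $F$ is a colimit of functors $X\mapsto X^T$ with $T$ a finite set. It suffices to treat these. If $X$ is connected then, for any map $T\to X$, the map $(K\sqcup T)_+\to X$ is a graph extension if and only if $K_+\to X$ is. Hence
$$\colim_{X\in\cX(K)}X^T\simeq\cX(K\sqcup T),$$
and we must show that the forgetful map $\cX(K\sqcup T)\to\cX(K)$ is a stable homology equivalence. It has a section $s$, which sends all of $T$ to the basepoint, and $q\circ s\simeq\sigma^{|T|}\circ q$. By Theorem \ref{thm:stability} for $K$ and for $K\sqcup T$, the section is a stable homology equivalence. Therefore the forgetful map is one too.
\end{proof}

Let $D(X)$ be the fibre of $\Omega^\infty(E\wedge X)\to\Omega^\infty(\Lambda\wedge X)$ over the image of $c$. By \eqref{eq:trunc} it is a torsor for
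$$A(X)=\Omega^\infty(E'\wedge X),$$
naturally in the space $X$ under $K_+$; it is non-empty because $E'\wedge X$ is connective. The functor $A$ preserves sifted colimits, since $\Omega^\infty$ does so on connective spectra \cite[Proposition 1.4.3.9]{Lurie}. The same then holds for its smash powers, so by Lemma \ref{lem:coefficients}
\begin{equation}\label{eq:vanish}
\mathcal{H}_*(A^{\wedge r})=0\quad\text{for all } r\geq 1.
\end{equation}
The torsor need not have a natural trivialisation, so the lemma does not apply to $D$ directly.

\begin{proposition}\label{prop:torsor}
The map $\mathcal{H}_*(D_+)\to\mathcal{H}_*(S^0)$ is an isomorphism.
\end{proposition}

\begin{proof}
Write $G_r=D_+\wedge A^{\wedge r}$. The homotopy orbit space $D\hq A$ is contractible, so the skeleta of the bar construction give a natural filtration of $S^0\simeq(D\hq A)_+$ with quotients $\Sigma^sG_s$ for $s\geq 0$. Smashing with $A^{\wedge r}$, we find that the cofibre of the projection $G_r\to A^{\wedge r}$ has an exhaustive filtration with quotients
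\begin{equation}\label{eq:quotients}
\Sigma^sG_{r+s},\qquad s\geq 1.
\end{equation}

We claim that $\mathcal{H}_*(G_r)=0$ for all $r\geq 1$. If not, let $i$ be minimal such that $\mathcal{H}_i(G_r)\neq 0$ for some $r\geq 1$. For connected $X$ the space $A(X)$ is connected, so $G_r(X)$ is $(r-1)$-connected. Thus any such $r$ is at most $i$, and we choose the largest. Then $\mathcal{H}_{i+1}$ vanishes on all the functors \eqref{eq:quotients}: for $s=1$ by maximality of $r$, and for $s\geq 2$ by minimality of $i$. Hence $\mathcal{H}_i(G_r)$ injects into $\mathcal{H}_i(A^{\wedge r})$, contradicting \eqref{eq:vanish}.

The proposition follows from the claim by taking $r=0$ in \eqref{eq:quotients}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Psi}]
Consider $\Psi$ as a map over $\Sym(\cP^\theta)$. By Lemma \ref{lem:grushko} and Construction \ref{const:Psi}, the induced map of fibres over $(K,c)$ is the composite
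$$\colim_{X\in\cX(K)}D(X)\lra\cX(K)\overset{q}\lra\cF.$$
These are stable homology equivalences by Proposition \ref{prop:torsor} and Theorem \ref{thm:stability}.
\end{proof}

\section{Stable homology and group completion}\label{sec:gc}

\subsection{The Pontryagin--Thom map}

For a pointed space $X$ let $\theta_X$ be the composite $B\times X\to B\to BO(2n)$, so that $\MTtheta_X=E\wedge X_+$. Let $\NN(X)$ be the moduli space of all compact connected $\theta_X$-manifolds with boundary $S^{2n-1}$, where the boundary has the $\theta$-structure fixed in Section \ref{sec:intro-theta} and is sent to the basepoint of $X$. Gluing manifolds into little discs makes this an $E_{2n}$-algebra.

We recall the parametrised Pontryagin--Thom construction \cite{GMTW,GRWmonoids}. Attaching $\bR^{2n}\setminus D^{2n}$ to a manifold in $\NN(X)$, we may regard it as a submanifold of $\bR^{2n}\times\bR^\infty$ which agrees with $\bR^{2n}\times\{0\}$ outside a compact set. Scanning gives a point of the $2n$-fold loop space of $\Omega^{\infty-2n}\MTtheta_X$, based at the point determined by $\bR^{2n}$. After translating that point to zero we have a map of $E_{2n}$-algebras
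$$\alpha_X:\NN(X)\lra\Omega^\infty(E\wedge X_+)\simeq\Omega^\infty E\times\Omega^\infty(E\wedge X),$$
natural in $X\in\cS_*$.

As wedge sum is the coproduct in $\cS_*$, the colimits over $\cG$ of both sides are again $E_{2n}$-algebras. A manifold $W\in\cM^\theta$ has a canonical $n$-connected map to $B\pi_1(W)\in\cG$, sending its simply-connected boundary to the basepoint. This identifies $\cM^\theta$ with the subalgebra of $\colim_{X\in\cG}\NN(X)$ consisting of the components on which $W\to X$ is $n$-connected. The $\alpha_X$ therefore assemble to a map of $E_{2n}$-algebras over $\cG$,
$$\Phi:\cM^\theta\lra\Omega^\infty E\times\cA.$$

Let $W_{1,1}$ be the punctured $S^n\times S^n$. By \cite[Section 2.2]{GRW} it has a framing which induces an admissible $\theta$-structure in the sense of that paper. Every stable framing of $W_{1,1}$ extends over $S^n\times S^n$, because the latter is stably parallelisable and its top cell is attached by a Whitehead product. Since $\theta$ is pulled back from $BO$, the admissible structure may thus be taken to be the fixed one on the boundary. This defines $h\in\pi_0\cM^\theta$. For $u$ we take the punctured $S^1\times S^{2n-1}$ with the structure given by any stable framing of $S^1\times S^{2n-1}$.

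Write $\NN_n(X)\subset\NN(X)$ for the subspace on which $W\to B\times X$ is $n$-connected. We use the following case of \cite[Theorem 1.5]{GRW}, which is valid in dimension $4$. The map appearing there differs from $\alpha_X$ by a translation.

\begin{theorem}[Galatius--Randal-Williams]\label{thm:GRW}
If $X$ is connected and $\NN_n(X)\neq\emptyset$, then $\alpha_X$ induces an isomorphism
$$H_*(\NN_n(X))[h^{-1}]\lra H_*(\Omega^\infty(E\wedge X_+)).$$
\end{theorem}

\begin{corollary}\label{cor:Phi}
The map $\Phi$ induces an isomorphism
$$H_*(\cM_0^\theta)[h^{-1}]\lra H_*(\Omega^\infty E\times\cA).$$
\end{corollary}

\begin{proof}
As $B$ is $(n-1)$-connected, the fibre of $\cM_0^\theta\to\cG$ over $X$ is $\NN_n(X)$. The space $B\times X$ has a model with finite $n$-skeleton, so surgery below the middle dimension in the interior of $D^{2n}$ produces a point of $\NN_n(X)$; see \cite[Proposition 4]{Kreck}. Multiplication by $h$ covers the identity of $\cG$, and is an equivalence on the target of $\Phi$. Thus $\Phi$ induces a map over $\cG$ from the telescope of $h$ on $\cM_0^\theta$ to $\Omega^\infty E\times\cA$. By Theorem \ref{thm:GRW} it is a homology equivalence on each fibre, and hence is a homology equivalence.
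\end{proof}

\subsection{Proofs of the results of the introduction}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
By Galatius' theorem \cite{Gal} the group completion of the $E_\infty$-space $\cF$ is $QS^0$, so there is an $E_\infty$-map $\cF\to QS^0$ inducing $H_*(\cF)[\sigma^{-1}]\cong H_*(QS^0)$. The map in the theorem is the composite
\begin{align*}
\cM^\theta\overset{\Phi}\lra\Omega^\infty E\times\cA &\xrightarrow{1\times\Psi}\Omega^\infty E\times\cF\times\Sym(\cP^\theta)\\
&\lra\Omega^\infty E\times QS^0\times\Sym(\cP^\theta).
\end{align*}
Since $\pi_0(E\wedge S^1)=\pi_{-1}E=0$, the $\cA$-coordinate of $\Phi(u)$ lies in the component of $(S^1,0)$. Its other coordinate is invertible. So inverting $u$ on $H_*(\Omega^\infty E\times\cA)$ is the same as inverting $\sigma$, and (i) follows from Corollary \ref{cor:Phi} and Theorem \ref{thm:Psi}.

For (ii), choose $v\in\pi_0\cM_0^\theta$ represented by a simply-connected manifold; we have seen that one exists. Multiplication by $v$ sends $\cM^\theta$ into $\cM_0^\theta$, so these two spaces have the same homology after inverting $v$. The image of $v$ in the target is invertible. By (i) we therefore have a ring isomorphism
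$$H_*(\cM^\theta)[h^{-1},u^{-1},v^{-1}]\cong H_*\big(\Omega^\infty E\times QS^0\times\Sym(\cP^\theta)\big),$$
which in degree zero comes from an isomorphism of monoids of components. Now invert all components. By the group completion theorem \cite{MS}, the induced map of group completions is a homology equivalence, and as a map of loop spaces it is then an equivalence. Finally, the group completion of $\Sym(\cP^\theta)$ is $Q(\cP^\theta_+)$ by the Barratt--Priddy--Quillen--Segal theorem \cite{Segal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:fixed}]
Take $n=2$ and $B'=BSO$. The oriented bordism groups in degrees $0,1,2,3$ are $\bZ,0,0,0$, so the hypotheses of Section \ref{sec:intro-theta} hold, $\Lambda\simeq\Sigma^{-4}H\bZ$, and $\cP^\theta=\cP$. Theorem \ref{thm:main} is Theorem \ref{thm:theta} (ii).

A manifold $M$ lies in $\cM_0^\theta$ exactly when $w_2$ is non-zero on $\pi_2(M)$, that is, when its universal cover is not spin. In that case $\hocolim_gB\Diff(M_g,D^4)$ is equivalent to the component containing $M$ of the telescope of $hu$ on $\cM_0^\theta$. Theorem \ref{thm:fixed} is the restriction of Theorem \ref{thm:theta} (i) to this component.
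\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aspherical}]
A subgroup of infinite index in $\pi_1(N)$ has vanishing $H_4$, as it is the fundamental group of a non-compact aspherical $4$-manifold. Since $H_4(N)\neq 0$, it follows that $\pi_1(N)$ is prime. The space $Z(N)$ is equivalent to the discrete set $H_4(N)$, so $\cP(M)$ is the classifying space of the stabiliser $\hAut^+(N)$ of the fundamental class. If $N$ is hyperbolic, then $\hAut^+(N)\simeq\mathrm{Isom}^+(N)$ by Mostow rigidity. In this case $\cP(M)$ and $Q_0S^0$ are rationally acyclic, and the rational cohomology of $\Omega_0^\infty\MTSO(4)$ is the free graded-commutative algebra on the positive-degree part of $H^*(\MTSO(4);\bQ)\cong\Sigma^{-4}\bQ[e,p_1]$.
\end{proof}

\end{document}
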